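\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{The exact range of uniqueness in the\\ $L_p$ dual Minkowski problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\Var}{\operatorname{Var}}

\newtheorem{lemma}{LEMMA}[section]
\newtheorem{theo}[lemma]{THEOREM}
\newtheorem{claim}[lemma]{CLAIM}
\newtheorem{prop}[lemma]{PROPOSITION}
\newtheorem{problem}[lemma]{PROBLEM}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We find all pairs $p<q$ for which every convex body in $\R^n$ with the origin in its interior is determined by its $L_p$ $q$th dual curvature measure. Leaving aside the classical Minkowski problem, this is the case if and only if $n-1<q\leq n$ and $p\geq q-\Lambda_n(q)$, where $\Lambda_n(q)>0$ is given by an explicit one-dimensional formula. For all other pairs, uniqueness fails even for smooth positive data. We also obtain the optimal $L_p$ Brunn-Minkowski inequality for dual quermassintegrals. No symmetry is assumed, and the data need not be close to a constant.
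\end{abstract}

\noindent{\bf MSC classes:} 52A20 (35J96, 52A40)

\section{Introduction}

Minkowski's theorem says that the surface area measure determines a convex body up to translation. Lutwak's $L_p$ surface area measure determines the body if $p>1$ and $p\neq n$ (see Lutwak \cite{Lut93} and Hug, Lutwak, Yang, Zhang \cite{HLYZ05}). It does not if $p<1$ (see Chen, Li, Zhu \cite{CLZ17,CLZ19}, Jian, Lu, Wang \cite{JLW15} and E.~Milman \cite{Mil24}). Lutwak, Yang, Zhang \cite{LYZ18} merged these measures with the dual curvature measures of Huang, Lutwak, Yang, Zhang \cite{HLYZ16} into a family depending on two parameters $p$ and $q$, and asked when a measure in this family determines the body. The present paper answers this question for the standard, Euclidean, version of the family.

We first fix the terminology; more details are given in Section~\ref{sec-basic}. Let $n\geq 2$. We write $\K^n_o$ for the family of convex bodies in $\R^n$ containing the origin, and $\K^n_{(o)}$ for those containing it in the interior. The support function, the radial function and the Gauss map of $K$ are $h_K$, $\varrho_K$ and $\nu_K$. For $K\in\K^n_{(o)}$ and $p,q\in\R$, the $L_p$ $q$th dual curvature measure $\tC_{p,q,K}$ on $S^{n-1}$ is defined by
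\begin{equation}
\label{Cpq}
\int_{S^{n-1}}g\,d\tC_{p,q,K}=\int_{\partial K}g(\nu_K(x))\,\langle x,\nu_K(x)\rangle^{1-p}\,|x|^{q-n}\,d\HH^{n-1}(x).
\end{equation}
The $L_p$ dual Minkowski problem prescribes this measure. In the smooth case, it is the Monge-Amp\`ere equation
\begin{equation}
\label{MA}
\MM(h):=\left(|\nabla h|^2+h^2\right)^{\frac{q-n}2}h^{1-p}\det(\nabla^2h+hI)=f
\end{equation}
for a positive function $h$ on $S^{n-1}$ with $\nabla^2h+hI>0$. The case $q=n$ is the $L_p$ Minkowski problem.

If $p>q$, then a comparison argument gives uniqueness. This is due to \cite{LYZ18} for polytopes, to Huang, Zhao \cite{HuZ18} for smooth bodies, and to Xi, Zhang \cite{XiZ22} in general.

\begin{theo}[\cite{HuZ18}, \cite{LYZ18}, \cite{XiZ22}]
\label{known}
If $p>q$ and $K,L\in\K^n_{(o)}$ satisfy $\tC_{p,q,K}=\tC_{p,q,L}$, then $K=L$.
\end{theo}

For $p<q$ and $q\neq n$, the uniqueness theorems that we know of restrict either the data or the bodies. B\"or\"oczky, Chen, Liu, Saroglou \cite{BCLS} prove uniqueness when $|p|<1$, $q$ is close to $n$, and $f$ is H\"older close to a constant. Further near isotropic results are due to Chen, Tang, Wang \cite{CTW}. In the opposite direction, examples of non-uniqueness are given by Li, Liu, Lu \cite{LLL22} for $p<0<q$, and by Xiong, Yang \cite{XiY} for $p=0$ and $q>n$. The planar equation with constant $f$ is analysed completely by Li, Wan \cite{LiW} and Tao \cite{Tao}.

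For $n-1<q\leq n$, let
\begin{equation}
\label{Lambda}
\Lambda_n(q)=\inf_{\delta>0}\ \frac{d}{d\delta}\left(\int_0^\infty\frac{du}{(1+\delta u)^q\,|1-u|^{n-q}}\right)^{-1},
\end{equation}
and let $\Lambda_n(q)=0$ for all other $q\in\R$. Our main result is the following.

\begin{theo}
\label{main}
Let $n\geq 2$, $p<q$ and $(p,q)\neq(1,n)$.
\begin{description}
\item{(i)} If $p\geq q-\Lambda_n(q)$, then $\tC_{p,q,K}=\tC_{p,q,L}$ implies $K=L$ for all $K,L\in\K^n_{(o)}$.
\item{(ii)} If $p<q-\Lambda_n(q)$, then there is a positive $f\in C^\infty(S^{n-1})$ for which \eqref{MA} has two different positive $C^\infty$ solutions.
\end{description}
\end{theo}

\noindent{\bf Remarks.}
\begin{itemize}
\item We have $\Lambda_n(n)=n-1$. For $n-1<q<n$, Lemma~\ref{R-real} shows that
$$
\tfrac12(n-1)(q-n+1)\leq\Lambda_n(q)<(n-1)(q-n+1),
$$
and hence $1<q-\Lambda_n(q)<q$. In the plane, the threshold is
$$
q-\Lambda_2(q)=\frac{q(3-q)}2\quad\mbox{for }1<q\leq 2.
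$$
\item The condition $p>q$ in Theorem~\ref{known} cannot be relaxed to any $p<q$ if $q\leq n-1$ or $q>n$. In particular, the uniqueness in the $L_p$ Minkowski problem for $1<p<n$ survives a small decrease of $q$ from $n$, but no increase.
\item The pairs $(p,q)$ in the near isotropic theorem of \cite{BCLS} fall under (ii). So the assumption there on $f$ cannot be dropped for any of them.
\item If $n-1<q<n$ and $q-\Lambda_n(q)<p<q$, then (i) also holds for Alexandrov solutions in $\K^n_o$ in the sense of \cite{BoF19,BCLS}. These are the bodies for which \eqref{Cpq} is a finite measure and $\langle x,\nu_K(x)\rangle>0$ at $\HH^{n-1}$ a.e. $x\in\partial K$.
\end{itemize}

Our argument leaves one borderline case of the last remark open.

\begin{problem}
If $n-1<q<n$ and $p=q-\Lambda_n(q)$, does uniqueness hold among Alexandrov solutions with the origin on the boundary?
\end{problem}

Behind Theorem~\ref{main} there is a sharp inequality for the dual quermassintegral $\tV_q(K)=\frac1n\int_{S^{n-1}}\varrho_K^q\,d\HH^{n-1}$. For $p>0$, let $(1-t)K+_ptL$ be the largest convex body whose support function is at most $((1-t)h_K^p+th_L^p)^{1/p}$.

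\begin{theo}
\label{BM}
For $n\geq2$ and $0<p<q$, the inequality
\begin{equation}
\label{BM-eq}
\tV_q\big((1-t)K+_ptL\big)^{\frac pq}\geq(1-t)\tV_q(K)^{\frac pq}+t\,\tV_q(L)^{\frac pq}
\end{equation}
holds for all $K,L\in\K^n_o$ and $t\in[0,1]$ if and only if $p\geq q-\Lambda_n(q)$.
\end{theo}

The inequality was known for $p\geq q$ by \cite{XiZ22}, and for $q=n$ and $p\geq1$ by Firey \cite{Fir62}. Theorem~\ref{BM} shows that if $q>1$, then $\tV_q^{1/q}$ is concave on $\K^n_o$ under Minkowski addition only when $q=n$. Origin symmetric bodies behave very differently: for them, this concavity holds for $0<q\leq n$ by Sadovsky, Zhang \cite{SaZ}. For the volume, even the case $p=0$ has recently been established for symmetric bodies in \cite{OpenAI}, and for centered bodies by Liu, Sun, Xiong \cite{LSX}. We use none of these three results.

Both theorems are derived from an eigenvalue estimate. Let $\K^\infty_+$ consist of the bodies in $\K^n_{(o)}$ with $C^\infty$ boundary of positive curvature. For $K\in\K^\infty_+$, the linearization of \eqref{MA} involves a weighted version $L_K$ of the Hilbert-Brunn-Minkowski operator studied by Kolesnikov, E.~Milman \cite{KoM22}, see \eqref{linearization}. Let $\lambda(K)$ be the smallest positive eigenvalue of $-L_K$. For $q=n$, Hilbert proved that $\lambda(K)=n-1$ for every $K$.

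\begin{theo}
\label{gap}
For $n\geq 2$ and $q\in\R$, we have $\inf_{K\in\K^\infty_+}\lambda(K)=\Lambda_n(q)$. Moreover, if $n-1<q<n$ and $\kappa\in(0,1]$, then there is $\Lambda'>\Lambda_n(q)$ such that $\lambda(K)\geq\Lambda'$ whenever $\min\varrho_K\geq\kappa\max\varrho_K$.
\end{theo}

The lower bound uses the localization method of Gromov, V.~Milman \cite{GrM87} and Kannan, Lov\'asz, Simonovits \cite{KLS95} to pass to planar sectors. There we prove a sharp Hardy inequality by comparing the body with its tangent cones. For $q=n$, the one-dimensional statement is a dimensional Brascamp-Lieb inequality of the type found by Bobkov, Ledoux \cite{BoL09} and Nguyen \cite{Ngu14}. The idea of deducing non-uniqueness from an eigenvalue crossing a critical value comes from E.~Milman \cite{Mil24}.

The two ends of the interval $(n-1,n]$ have simple explanations. If $q\leq n-1$, then the parts of a thin spike at different distances from the origin contribute almost independently to $\tV_q$. If $q>n$, then the same is true of the two halves of a long spindle, whose waist carries almost no weight.

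The paper is organized as follows. Section~\ref{sec-basic} introduces $L_K$, and Section~\ref{sec-constant} analyses the constant $\Lambda_n(q)$. The lower bound in Theorem~\ref{gap} is proved in Section~\ref{sec-lower}, and the matching examples are built in Section~\ref{sec-examples}. Section~\ref{sec-proofs} contains the proofs of Theorems~\ref{main} and \ref{BM}.

\section{Notation and the linearized equation}
\label{sec-basic}

Our reference for convexity is Schneider \cite{Sch14}. We write $\tC_{q,K}=\tC_{0,q,K}$, so that $d\tC_{p,q,K}=h_K^{-p}d\tC_{q,K}$. The measure $\tC_{q,K}$ is the image of $\varrho_K^q\,d\HH^{n-1}$ under the map $v\mapsto\nu_K(\varrho_K(v)v)$. Its total mass is $n\tV_q(K)$, and it is weakly continuous in $K\in\K^n_{(o)}$ (see \cite{HLYZ16}).

The gauge $\|\cdot\|_K$ is the convex $1$-homogeneous function equal to $1/\varrho_K$ on $S^{n-1}$. Any $K\in\K^n_{(o)}$ can be approximated by bodies in $\K^\infty_+$: average the gauge over rotations near the identity against a smooth conjugation invariant density, and add a small multiple of $|x|$. This {\it regularization} preserves the orthogonal symmetries of $K$. The new gauges converge uniformly on $S^{n-1}$, and locally in $C^2$ where $\|\cdot\|_K$ is smooth.

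Let $K\in\K^\infty_+$, $h=h_K$ and $A=\nabla^2h+hI$, and let $X=\nabla h+hu$ be the boundary point with normal $u$. Then $d\tC_{q,K}=|X|^{q-n}h\det A\,d\HH^{n-1}$. If $h$ is replaced by $he^{tz}$, then the derivatives of $A$ and $X$ at $t=0$ are
$$
zA+\nabla h\otimes\nabla z+\nabla z\otimes\nabla h+h\nabla^2z\quad\mbox{and}\quad zX+h\nabla z.
$$
Since $\nabla|X|=A\nabla h/|X|$ and the cofactor matrix of $A$ is divergence free, we get
\begin{equation}
\label{linearization}
\frac{d}{dt}\Big|_{t=0}\log\MM(he^{tz})=L_Kz+(q-p)z,
\end{equation}
where
$$
L_Kz=\frac{\operatorname{div}\left(|X|^{q-n}h^2\det A\cdot A^{-1}\nabla z\right)}{|X|^{q-n}h\det A}.
$$
The operator $L_K$ is elliptic and symmetric in $L^2(\tC_{q,K})$. For the unit ball, it is the spherical Laplacian. We set
$$
\EE_K(z)=\int h\,\langle A^{-1}\nabla z,\nabla z\rangle\,d\tC_{q,K},\qquad
\Var_K(z)=\min_{c\in\R}\int(z-c)^2\,d\tC_{q,K}.
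$$
Thus $\lambda(K)$ is the infimum of $\EE_K(z)/\Var_K(z)$ over non-constant smooth $z$.

We will mostly regard $z$ as a $0$-homogeneous function of the boundary point $x=X(u)$. Write $\varphi=\|\cdot\|_K$. From $D\varphi(X)=u/h$ we obtain $D^2\varphi(dX,dX)=A(du,du)/h$. Therefore
\begin{equation}
\label{radial}
\EE_K(z)=\int_{S^{n-1}}\Gamma(z)\,\varphi^{-q}\,d\HH^{n-1},\qquad
\Gamma(z)(x)=\max_{e\notin\R x}\frac{\varphi(x)\,(\partial_ez(x))^2}{\partial_e^2\varphi(x)},
\end{equation}
and the variance is taken with respect to $\varphi^{-q}d\HH^{n-1}$.

Finally, let $p,q>0$, and let $K_t\in\K^\infty_+$ be a family for which $h_{K_t}^p$ is affine in $t$. Put $F(t)=n\tV_q(K_t)$ and $z=\partial_t\log h_{K_t}$, so that $\partial_tz=-pz^2$. By \eqref{linearization}, the density of $\tC_{q,K_t}$ has logarithmic derivative $L_{K_t}z+qz$. Hence
$$
F'=q\int z\,d\tC_{q,K_t},\qquad F''=q(q-p)\int z^2\,d\tC_{q,K_t}-q\,\EE_{K_t}(z),
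$$
and it follows that
\begin{equation}
\label{second-var}
\big(F^{\frac pq}\big)''=pF^{\frac pq-1}\big[(q-p)\Var_{K_t}(z)-\EE_{K_t}(z)\big].
\end{equation}

\section{The constant $\Lambda_n(q)$ when $n-1<q<n$}
\label{sec-constant}

In this section and the next, we assume that $n-1<q<n$, and write
$$
m=n-1,\qquad s=n-q\in(0,1),\qquad r=1-s,\qquad \Lambda=\Lambda_n(q).
$$
Thus $q=m+r$. For $\zeta\in\mathbb{C}$, let
$$
j(\zeta)=\int_0^\infty\frac{du}{(1+u)^{q}|1-\zeta u|^{s}},\qquad
j_1(\zeta)=\int_0^\infty\frac{q\,u\,du}{(1+u)^{q+1}|1-\zeta u|^{s}},\qquad
R=\frac{j_1}{j^2}.
$$
The function differentiated in \eqref{Lambda} is $\mathcal{A}(\delta)=\delta/j(1/\delta)$, and $\mathcal{A}'(\delta)=R(1/\delta)$. So $\Lambda=\inf_{\zeta>0}R(\zeta)$.

For real $\zeta$, we abbreviate $c=1+\zeta$ and $a=1/j(\zeta)$. Integrating the derivative of $(1+u)^{-q}(1-\zeta u)|1-\zeta u|^{-s}$ over $(0,\infty)$ gives $cj_1=(m+rc)j-1$. This can be written in either of the forms
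\begin{equation}
\label{R-identity}
cR=a(m+rc-a),\qquad c(rm-R)=(m-a)(rc-a).
\end{equation}
The substitution $t=u/(1+u)$ shows that
\begin{equation}
\label{beta}
j=\int_0^1(1-t)^{m-1}|1-ct|^{-s}dt,
\end{equation}
and hence for $c>0$,
\begin{equation}
\label{cj}
cj=\int_0^c\left(1-\frac vc\right)^{m-1}|1-v|^{-s}dv.
\end{equation}

\begin{claim}
\label{special}
If $c=m/r$, then $a<m$.
\end{claim}
\begin{proof}
If $m=1$, then $mj=1+(1/r-1)^r>1$ by \eqref{cj}.

Let $m\geq2$. The function $G(v)=(1-rv/m)_+^{m-1}$ is convex, and $G(1)\geq e^{-r}$. Moreover, $rG$ is a probability density on $(0,\infty)$ whose mass beyond $v$ is at most $e^{-rv}$. By \eqref{cj},
$$
mj-1=\int_0^\infty rG(v)\left(|1-v|^{-s}-1\right)dv.
$$
By convexity, the integral over $(0,2)$ is at least $2rG(1)\int_0^1(y^{-s}-1)\,dy\geq 2se^{-r}$. For $v>2$, we have $1-(v-1)^{-s}\leq\min\{1,s(v-2)\}$. So the rest of the integral is at least $-\min\{1,s/r\}e^{-2r}\geq-2se^{-2r}$, and $mj>1$.
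\end{proof}

\begin{lemma}
\label{R-real}
\begin{description}
\item{(i)} If $\zeta\leq0$, then $R(\zeta)\geq rm$.
\item{(ii)} If $\zeta>0$ and $R(\zeta)<rm$, then $a<\min\{m,rc\}$.
\item{(iii)} $rm/2\leq\Lambda<rm$.
\end{description}
\end{lemma}
\begin{proof}
(i) If $c<0$, then \eqref{beta} gives $a>m>rc$. If $0<c\leq1$, then \eqref{beta} and \eqref{cj} give $rc\leq a<m$. In both cases, \eqref{R-identity} yields $R\geq rm$. The case $c=0$ follows by continuity.

(ii) By \eqref{R-identity}, $m-a$ and $rc-a$ have the same sign, so it is enough to see that one of them is positive. The right side of \eqref{cj} increases with $c$. Hence Claim~\ref{special} gives $a<rc$ for $c\geq m/r$.

For $1<c\leq m/r$, consider $\mathcal{A}(\delta)-m\delta=\delta(a-m)$ with $\delta=1/\zeta$. It is negative at the value of $\delta$ corresponding to $c=m/r$. At any of its zeros, its derivative is $R-m=rm-m<0$ by \eqref{R-identity}. So it stays negative for all larger $\delta$, and $a<m$.

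(iii) Claim~\ref{special} and \eqref{R-identity} show that $R<rm$ at $c=m/r$.

For the lower bound, we may assume that $\zeta>0$ and $R(\zeta)<rm$. Split \eqref{cj} at $v=1$ to get
$$
rcj\leq1+r\int_0^c\left(1-\frac yc\right)^{m-1}y^{r-1}dy\leq1+\left(\frac cm\right)^r.
$$
Here the integral term is the $r$th moment of a random variable with tail $(1-y/c)^{m-1}$ on $(0,c)$ and mean $c/m$, so the second step is Jensen's inequality. Write $c/m=e^t$ and $\sigma=1/(1+e^{rt})$; then $a\geq rc\sigma$. By (ii), $a$ lies in the range where $a(m+rc-a)$ is increasing. Therefore
$$
\frac{R}{rm}\geq\sigma+re^t\sigma(1-\sigma)=\frac12+\frac{re^t-\sinh(rt)}{2(1+\cosh(rt))}\geq\frac12 .\qedhere
$$
\end{proof}

\noindent{\bf Remark.} If $n=2$ and $\zeta=e^t$, then $a=rc/(1+e^{rt})$, and \eqref{R-identity} becomes
$$
\frac Rr=\frac{1+r}2+\frac{g(t)}{2(1+\cosh(rt))},\qquad g(t)=re^t-\sinh(rt)-r\cosh(rt).
$$
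As $g(0)=0$ and $(e^{-t}g)'=(1-r^2)e^{-t}\sinh(rt)$, we have $g\geq0$. Hence $\Lambda_2(q)=r(1+r)/2=q(q-1)/2$.

\begin{lemma}
\label{R-complex}
For $\kappa\in(0,1]$, let $Z_\kappa$ be the set of $\zeta\in\mathbb{C}$ such that $|1-\zeta u|\geq\kappa(1+u)$ for all $u\geq0$. Then $\Lambda':=\inf_{Z_\kappa}R>\Lambda$.
\end{lemma}
\begin{proof}
Since $s<1$, the function $|w|^{-s}$ on $\mathbb{C}$ is a constant multiple of $\int_0^\pi|{\rm Re}(e^{i\theta}w)|^{-s}d\theta$. Apply this to $w=1-\zeta u$ with $\zeta\notin\R$, and substitute $\xi={\rm Re}\,\zeta-\tan\theta\cdot{\rm Im}\,\zeta$. We obtain a probability measure $\pi$ on $\R$ with positive density such that
$$
|1-\zeta u|^{-s}=\int|1-\xi u|^{-s}d\pi(\xi)\quad\mbox{for all }u\geq0.
$$
By Lemma~\ref{R-real}, $R\geq\Lambda$ on $\R$, with strict inequality on $(-\infty,0]$. Thus
$$
j_1(\zeta)=\int Rj^2\,d\pi>\Lambda\int j^2\,d\pi\geq\Lambda\, j(\zeta)^2.
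$$
The real points of $Z_\kappa$ are negative, so $R>\Lambda$ everywhere on $Z_\kappa$.

The set $Z_\kappa$ is closed, and $R$ is continuous on it by dominated convergence. For large $|\zeta|$, the bounds $\big|1-|\zeta|u\big|\leq|1-\zeta u|\leq1+|\zeta|u$ show that $j$ and $j_1$ are both of order $|\zeta|^{-s}$. So $R$ tends to infinity with $|\zeta|$, and the lemma follows.
\end{proof}

\section{Proof of the lower bound in Theorem~\ref{gap}}
\label{sec-lower}

For $q=n$, the bound is Hilbert's theorem, and for $q\notin(n-1,n]$ there is nothing to prove. So let $n-1<q<n$. Fix $K\in\K^\infty_+$ with $\min\varrho_K\geq\kappa\max\varrho_K$, and let $\Lambda'$ be as in Lemma~\ref{R-complex}. We start with the one-dimensional inequality.

\begin{lemma}
\label{Hardy}
Let $x(\tau)=x_0+\tau e$ be a line avoiding the origin, and let
$$
\varphi(\tau)=\|x(\tau)\|_K,\qquad w(\tau)=\varphi(\tau)^{-q}|x(\tau)|^{-s}.
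$$
Let $I\subset\R$ be a closed, possibly unbounded interval, and let $\tau_*$ be the minimum point of $\varphi$ on $I$. Then any bounded smooth function $z$ satisfies
$$
\Lambda'\int_I\big(z-z(\tau_*)\big)^2w\,d\tau\leq\int_I\frac{\varphi}{\varphi''}\,(z')^2w\,d\tau.
$$
\end{lemma}
\begin{proof}
We may assume that $z(\tau_*)=0$. The two sides of $\tau_*$ are treated alike, so we consider $\tau\in I$ with $\tau<\tau_*$, where $\varphi'(\tau)<0$. Replace $\varphi$ by its tangent at $\tau$, and let $M(\tau)$ be the resulting mass to the left of $\tau$:
$$
M(\tau)=\int_{-\infty}^\tau\big(\varphi(\tau)+\varphi'(\tau)(t-\tau)\big)^{-q}|x(t)|^{-s}dt.
$$
Put $b=-\varphi'(\tau)/\varphi(\tau)>0$, and substitute $t=\tau-u/b$. Identifying the plane spanned by the line with $\mathbb{C}$, we have $|x(t)|=|x(\tau)|\cdot|1-\zeta u|$ with $\zeta=e/(bx(\tau))$. Convexity gives $\varphi(t)\geq(1+u)\varphi(\tau)$, and hence $\zeta\in Z_\kappa$. Direct differentiation of $M$ and the same substitution show that
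$$
M=\frac wb\,j(\zeta),\qquad M'=w+\frac{\varphi''}{\varphi}\cdot\frac{w}{b^2}\,j_1(\zeta).
$$
By Lemma~\ref{R-complex},
$$
M'\geq w+\Lambda'PM^2,\qquad\mbox{where }P=\frac{\varphi''}{\varphi w}.
$$

Multiply this by $z^2$ and integrate by parts over $(\tau_1,\tau_*)$, where $\tau_1\in I$. The boundary term at $\tau_1$ is non-positive. The one at $\tau_*$ vanishes, because $M=O(1/|\varphi'|)=O(1/|\tau-\tau_*|)$ there. Thus
$$
\int_{\tau_1}^{\tau_*}z^2w\leq\int_{\tau_1}^{\tau_*}\left(-2zz'M-\Lambda'Pz^2M^2\right)\leq\frac1{\Lambda'}\int_{\tau_1}^{\tau_*}\frac{(z')^2}P .
$$
It remains to let $\tau_1$ tend to the left end of $I$.
\end{proof}

We use the localization lemma in the following form, see \cite[Section~2]{KLS95}.

\begin{theo}[Kannan, Lov\'asz, Simonovits]
\label{KLS}
Let $T\subset\R^m$ be a bounded open convex set, and let $g_1,g_2$ be continuous on its closure with $\int_Tg_1=0$ and $\int_Tg_2>0$. Then there are $y_0,y_1\in T$ and an affine function $\ell\geq0$ on $[0,1]$ such that, for $y_t=(1-t)y_0+ty_1$,
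$$
\int_0^1g_1(y_t)\ell(t)^{m-1}dt=0\quad\mbox{and}\quad\int_0^1g_2(y_t)\ell(t)^{m-1}dt>0.
$$
\end{theo}

\noindent{\it Proof of $\lambda(K)\geq\Lambda'$.} Suppose not, and write $\varphi=\|\cdot\|_K$. By \eqref{radial}, there is a smooth $0$-homogeneous function $z$ such that, with respect to $\varphi^{-q}d\HH^{n-1}$ on $S^{n-1}$,
\begin{equation}
\label{bad}
\int z=0\quad\mbox{and}\quad\int\big(\Lambda'z^2-\Gamma(z)\big)>0.
\end{equation}
By continuity, $z$ has integral zero on some pair of opposite hemispheres, and then \eqref{bad} holds on one of them. Project this hemisphere radially onto its tangent hyperplane at the pole. The measure becomes $\varphi(x)^{-q}|x|^{-s}d\HH^{n-1}(x)$. After subtracting a small constant from $z$, we see that \eqref{bad} holds on a large ball $T$ in this hyperplane.

By Theorem~\ref{KLS}, \eqref{bad} holds on a segment with respect to the density $\ell^{n-2}\varphi^{-q}|x|^{-s}$. (For $n=2$, just take $T$ itself and $\ell=1$.) The segment is not a point, because $z=0$ and $\Lambda'z^2>\Gamma(z)$ cannot hold at the same point.

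Extend $\ell$ linearly to the plane spanned by the segment. Then the density is homogeneous of degree $n-2-q-s=-2$. Therefore radial projection onto the line $\{\ell=1\}$ of this plane turns it into a constant multiple of $\varphi^{-q}|x|^{-s}d\tau$ on an interval $I$. On this line, $\Gamma(z)\geq\varphi\,(z')^2/\varphi''$ by \eqref{radial}. In the notation of Lemma~\ref{Hardy}, we have $\int_Izw=0$, and so
$$
\Lambda'\int_I\big(z-z(\tau_*)\big)^2w\geq\Lambda'\int_Iz^2w>\int_I\frac{\varphi}{\varphi''}(z')^2w.
$$
This contradicts that lemma. \hfill$\Box$

\section{Bodies of revolution and the upper bound in Theorem~\ref{gap}}
\label{sec-examples}

Now $q\in\R$ is arbitrary. Write $x=(x',x_n)$, and call a body or a function {\it rotational} if it is invariant under all orthogonal maps of $x'$. A rotational body has gauge $|x'|\varphi(\tau)$, where $\tau=x_n/|x'|$, and we call $\varphi$ its {\it profile}.

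For a rotational $K\in\K^\infty_+$ and a rotational $z$, formula \eqref{radial} shows that $\EE_K(z)/\int z^2d\tC_{q,K}$ equals
\begin{equation}
\label{quotient}
\int_\R\frac{\varphi}{\varphi''}(z')^2\varphi^{-q}\omega\,d\tau\Big/\int_\R z^2\varphi^{-q}\omega\,d\tau,\qquad\omega=(1+\tau^2)^{\frac{q-n}2}.
\end{equation}
Let $0=\lambda_0(K)<\lambda_1(K)<\ldots$ be the eigenvalues of $-L_K$ on rotational functions. They are simple, since a rotational eigenfunction solves a second order ODE and is determined by its value at a pole. Clearly $\lambda(K)\leq\lambda_1(K)$.

Stretching $K$ along the axis has the same effect on \eqref{quotient} as replacing $\omega$ by $(1+\varepsilon^2\tau^2)^{(q-n)/2}$, for any $\varepsilon>0$ we wish. Up to a constant factor, the limits are $\omega=1$ and $\omega=|\tau|^{q-n}$.

\begin{claim}
\label{test}
Let $\varphi$ be the profile of a rotational body in $\K^n_{(o)}$, and let $\omega$ be one of $(1+\tau^2)^{(q-n)/2}$, $1$ and $|\tau|^{q-n}$. Let $z_0,\ldots,z_k$ be Lipschitz functions with disjoint supports. Assume that their derivatives have compact support in an open set where $\varphi$ and $\omega$ are smooth and $\varphi''>0$. If all their quotients \eqref{quotient} are less than $\lambda$, then $\lambda_k(K)<\lambda$ for some rotational $K\in\K^\infty_+$.
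\end{claim}
\begin{proof}
First stretch the body if necessary, and then regularize it. In both steps the numerators converge, and Fatou's lemma applies to the denominators. Then use the min-max principle.
\end{proof}

We will prescribe a smooth, positive, decreasing and convex $\varphi$ on an interval $[\tau_0,T]$ with $0\leq\tau_0<T$. We always continue it by its tangent for $\tau<\tau_0$, and by $\varphi(T)\tau/T$ for $\tau>T$. Then $|x'|\varphi(\tau)$ is a supremum of functions $\alpha|x'|+\beta x_n$ with $\alpha\geq0$, so $\varphi$ is a profile.

The next statement completes the proof of Theorem~\ref{gap}. It also provides the second body that we need for non-uniqueness.

\begin{prop}
\label{two-bodies}
If $\lambda>\Lambda_n(q)$, then there are $k\geq1$ and rotational $K_0,K_1\in\K^\infty_+$ such that $\lambda_k(K_0)<\lambda<\lambda_k(K_1)$.
\end{prop}
\begin{proof}
We write $r=q-n+1$ and distinguish three cases, which together cover all possibilities.

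\medskip
\noindent{\bf Case 1:} $q\leq n-1$ or $\lambda>q-1$.

Let $K_1$ be the unit ball, and fix $k$ with $\lambda_k(K_1)>\lambda$. Suppose that $\varphi=y^\gamma$ and $\omega=y^{\rho-1}$ for some $\gamma\notin[0,1]$, where $y=\tau$ or $y=1-\tau$. Take a fixed bump function $\chi$ and $z=y^{(\gamma q-\rho)/2}\chi(N^{-1}\log y)$. As $N\to\infty$, the quotient \eqref{quotient} tends to
\begin{equation}
\label{hardy-constant}
\frac{(\rho-\gamma q)^2}{4\gamma(\gamma-1)}.
\end{equation}
The quotient does not change under dilations of $y$. So we can place $k+1$ such functions with disjoint supports either in $\{y>1\}$ or in $\{0<y<1\}$.

With $\omega=1$ and $\rho=1$, we may use $\varphi=\tau^\gamma$ on $[1,T]$ if $\gamma<0$, and $\varphi=(1-\tau)^\gamma$ on $[0,T]$, $T<1$, if $\gamma>1$. The infimum of \eqref{hardy-constant} over these $\gamma$ is $\max\{q-1,0\}$. This settles the cases $q\leq1$ and $\lambda>q-1$ by Claim~\ref{test}.

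If $1<q\leq n-1$, then $r\leq0$. We use $\omega=|\tau|^{q-n}$, $\rho=r$ and $\varphi=\tau^\gamma$ on $[1,T]$. As $\gamma$ increases to $r/q$, \eqref{hardy-constant} tends to $0$, and Claim~\ref{test} applies again.

\medskip
\noindent{\bf Case 2:} $n-1<q<n$ and $\lambda\leq q-1$.

Let $k=1$, and let $K_1$ be the unit ball, so that $\lambda_1(K_1)=n-1>\lambda$. In the notation of Section~\ref{sec-constant}, choose $\zeta>0$ with $R(\zeta)<\min\{\lambda,rm\}$. Put
$$
\delta=1/\zeta,\qquad\mathcal{A}=\delta a,\qquad\beta=r+q\delta=\delta(m+rc).
$$
Lemma~\ref{R-real} (ii) gives $\beta>2\mathcal{A}$.

Let $\omega=|\tau|^{-s}$. Let $\varphi=\tau^{-\delta}$ for $\tau\geq1$, continued by its tangent for $\tau<1$. Then $\int_{-\infty}^1\varphi^{-q}\omega=1/\mathcal{A}$, and $\varphi^{-q}\omega=\tau^{\beta-1}$ for $\tau\geq1$. Let $z=1$ for $\tau\leq1$, and $z=\tau^{\mathcal{A}-\beta}$ for $\tau\geq1$. The quotient of $z$ is
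$$
\frac{(\beta-\mathcal{A})^2}{\delta(1+\delta)(\beta-2\mathcal{A})}\Big/\left(\frac1{\mathcal{A}}+\frac1{\beta-2\mathcal{A}}\right)
=\frac{\mathcal{A}(\beta-\mathcal{A})}{\delta(1+\delta)}=R(\zeta)<\lambda
$$
by \eqref{R-identity}. For small $\theta>0$, the function $z_0=(\min\{z,1-\theta\}-\theta)_+$ also has quotient less than $\lambda$, and it vanishes beyond some $T_0$.

Let $z_1$ increase from $0$ to $1$ on $[T_0+1,T_0+2]$, and be constant on either side. Since $\int_1^\infty\tau^{\beta-1}d\tau=\infty$, the quotient of $z_1$ is less than $\lambda$ if we keep $\varphi=\tau^{-\delta}$ up to a large enough $T$. Claim~\ref{test} provides $K_0$.

\medskip
\noindent{\bf Case 3:} $q>n$ and $\lambda\leq q-1$.

Let $k=1$ and $\alpha=q-n>0$. Consider the gauge $|x'|+\eta|x|$, with profile $1+\eta\sqrt{1+\tau^2}$, and the weight $\omega$ in \eqref{quotient}. Let $z_0$ increase from $0$ to $1$ on $[1,2]$ and be constant on either side, and let $z_1(\tau)=z_0(-\tau)$. As $\eta\to0$, their numerators are $O(1/\eta)$, while their denominators are at least of order $\eta^{-1-\alpha}$. So Claim~\ref{test} provides $K_0$.

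It remains to find $K_1$ with $\lambda_1(K_1)>q-1$. For a rotational $K\in\K^\infty_+$, put $w=\varphi^{-q}\omega$, and let $W_-(\tau)$ and $W_+(\tau)$ be the integrals of $w$ to the left and to the right of $\tau$. Write $z$, up to a constant, as the integral of $z'(t)\mathbf{1}_{(t,\infty)}$ over $t$. By Minkowski's integral inequality, its variance is at most
$$
\left(\int|z'|\sqrt{\frac{W_-W_+}{W_-+W_+}}\,d\tau\right)^2.
$$
The Cauchy-Schwarz inequality now yields
\begin{equation}
\label{trace}
\frac1{\lambda_1(K)}\leq\int_\R\frac{W_-W_+}{W_-+W_+}\cdot\frac{\varphi''}{\varphi w}\,d\tau.
\end{equation}
For a non-smooth rotational body, read $\varphi''d\tau$ as a measure. The right side of \eqref{trace} is then continuous under regularization. Indeed, the factor multiplying $\varphi''$ is bounded and continuous, since $w$ is of order $|\tau|^{-n}$ at infinity, and it converges uniformly. The measures $\varphi''d\tau$ converge vaguely, and their total masses $\|e_n\|_K+\|-e_n\|_K$ converge as well.

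We take the cone with profile $\varphi=\max\{1+b(1-\tau),\tau\}$, where $b>0$, and stretch it so that $\omega$ tends to $|\tau|^\alpha$. The right side of \eqref{trace} tends to $(1+b)/(W_-^{-1}+W_+^{-1})$, where
$$
W_+=\frac1{n-1},\qquad W_-=\frac1b\int_0^\infty(1+u)^{-q}\left|1-\frac ub\right|^\alpha du.
$$
As $q>n\geq2$, dominated convergence shows that
$$
bW_-=\frac1{q-1}-\frac{\alpha+o(1)}{(q-1)(q-2)b}\quad\mbox{as }b\to\infty.
$$
Consequently,
$$
W_-^{-1}+W_+^{-1}-(q-1)(1+b)\longrightarrow\frac{\alpha(q-1)}{q-2}-\alpha>0.
$$
So for large $b$, a regularization $K_1$ of a sufficiently stretched cone satisfies $\lambda_1(K_1)>q-1$.
\end{proof}

\section{Proof of Theorems~\ref{main} and \ref{BM}}
\label{sec-proofs}

\begin{proof}[Proof of Theorem~\ref{BM}]
Let $p<q-\Lambda_n(q)$. By Theorem~\ref{gap}, there are $K\in\K^\infty_+$ and a smooth $z$ with $\EE_K(z)<(q-p)\Var_K(z)$. For small $|t|$, the function $h_K(1+ptz)^{1/p}$ is the support function of some $K_t\in\K^\infty_+$. By \eqref{second-var}, $\tV_q(K_t)^{p/q}$ is strictly convex near $t=0$, so \eqref{BM-eq} fails.

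Conversely, let $q-\Lambda_n(q)\leq p<q$, and hence $p\geq1$. If $K,L\in\K^\infty_+$, then $K_t=(1-t)K+_ptL$ belongs to $\K^\infty_+$, and $h_{K_t}^p$ is affine in $t$. Theorem~\ref{gap} and \eqref{second-var} show that $\tV_q(K_t)^{p/q}$ is concave. The general case follows by approximation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} (i)]
For $q=n$, this is Lutwak's theorem \cite{Lut93,HLYZ05}, so let $n-1<q<n$. Given $K,L\in\K^n_{(o)}$, choose two centered balls such that both bodies lie strictly between them. Let $\kappa$ be the ratio of the radii, let $\Lambda'$ be as in Theorem~\ref{gap}, and put
$$
p'=\max\{1,q-\Lambda'\}<q-\Lambda_n(q)\leq p.
$$

The $L_{p'}$ combinations of close smooth approximations of $K$ and $L$ stay between the two balls. So $\tV_q^{p'/q}$ is concave along them by \eqref{second-var}. Compare the derivative at $t=0$ with the increment over $[0,1]$, and pass to the limit. This gives
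\begin{equation}
\label{Minkowski}
\int\left(\frac{h_L}{h_K}\right)^{p'}d\mu_K\geq\theta^{\frac{p'}q},\qquad\mbox{where }
\mu_K=\frac{\tC_{q,K}}{n\tV_q(K)},\quad\theta=\frac{\tV_q(L)}{\tV_q(K)}.
\end{equation}

Assume that $\tC_{p,q,K}=\tC_{p,q,L}$. Integrating $h_L^p$ against this measure, and then using Jensen's inequality and \eqref{Minkowski}, we get
\begin{equation}
\label{Jensen}
\theta=\int\left(\frac{h_L}{h_K}\right)^pd\mu_K\geq\left(\int\left(\frac{h_L}{h_K}\right)^{p'}d\mu_K\right)^{\frac p{p'}}\geq\theta^{\frac pq}.
\end{equation}
Since $p<q$, it follows that $\theta\geq1$. Exchanging $K$ and $L$ shows that $\theta=1$. Thus equality holds in Jensen's inequality, and as $p'<p$, we have $h_L=h_K$ at $\mu_K$ a.e. point. Hence $h_L=h_K$ on the support of the surface area measure of $K$. The body $K$ is the intersection of its supporting halfspaces with normals in this support, so $L\subset K$. By symmetry, $K=L$.

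Finally, we verify the remark about Alexandrov solutions $K,L\in\K^n_o$ when $p>q-\Lambda_n(q)$. Take $p'=q-\Lambda_n(q)$. For this exponent, \eqref{Minkowski} holds for all bodies in $\K^n_{(o)}$, and by continuity for all $L\in\K^n_o$. Apply it to $K-\varepsilon x_0$ and $L$, where $x_0\in{\rm int}\,K$. On $\partial K$, we have
$$
\langle x-\varepsilon x_0,\nu_K(x)\rangle\geq(1-\varepsilon)\langle x,\nu_K(x)\rangle\quad\mbox{and}\quad|x|\leq C|x-\varepsilon x_0|
$$
with $C$ independent of $\varepsilon$. As $1<p'<p$ and $\tC_{p,q,K}$ is finite, dominated convergence in \eqref{Cpq} yields \eqref{Minkowski} for $K$ and $L$. The argument based on \eqref{Jensen} now applies without change.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} (ii)]
Apply Proposition~\ref{two-bodies} with $\lambda=q-p$, and let $K_t=(1-t)K_0+tK_1$. The eigenvalue $\lambda_k(K_t)$ is simple, and therefore real analytic in $t$. So $\lambda_k(K_t)-\lambda$ changes sign at an isolated zero $t_*$. Let $h_*=h_{K_{t_*}}$. Let $z_t$ be the corresponding eigenfunction, normalized in $L^2(\tC_{q,K_t})$ and continuous in $t$, and put $z_*=z_{t_*}$. We write $(\cdot,\cdot)$ for the scalar product of $L^2(\tC_{q,K_{t_*}})$, and $\Pi$ for the orthogonal projection onto $z_*^\perp$.

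Consider the map $F(v)=\log\MM(h_*e^v)$ from a neighborhood of $0$ in the rotational functions of class $C^{2,1/2}$ to those of class $C^{0,1/2}$. By \eqref{linearization} and the Fredholm alternative, $F'(0)$ has kernel $\R z_*$ and range $z_*^\perp$. By the inverse function theorem,
$$
\xi=(v,z_*),\qquad y=\Pi F(v)
$$
are coordinates near $v=0$. We let them range over a product $(-\varepsilon,\varepsilon)\times Y$, where $Y$ is a ball. In these coordinates,
$$
F=y+\Phi(\xi,y)z_*
$$
for a real valued $C^1$ function $\Phi$. The function $w=\partial v/\partial\xi$ equals $z_*$ at $v=0$, and $F'(v)w=\partial_\xi\Phi\cdot z_*$.

Evaluate the last identity at $v_t=\log(h_{K_t}/h_*)$, where $F'(v_t)=L_{K_t}+\lambda$, and integrate it against $z_t\,d\tC_{q,K_t}$. We obtain
$$
\big(\lambda-\lambda_k(K_t)\big)\int wz_t\,d\tC_{q,K_t}=\partial_\xi\Phi\int z_*z_t\,d\tC_{q,K_t}.
$$
Both integrals are positive for $t$ close to $t_*$. Hence $\partial_\xi\Phi$ has opposite signs at two points $v_{t_-}$ and $v_{t_+}$. Their coordinates $y_-,y_+\in Y$ are $C^\infty$ functions.

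Suppose that $\Phi(\cdot,y)$ is injective for every $y$ on the segment $[y_-,y_+]$. Then each of these functions is strictly monotone. By continuity, $\Phi(\varepsilon/2,y)-\Phi(-\varepsilon/2,y)$ has a constant sign along the segment, so they are all monotone in the same direction. This contradicts the signs of $\partial_\xi\Phi$.

Therefore $\Phi(\xi_1,y)=\Phi(\xi_2,y)$ for some $C^\infty$ function $y$ and some $\xi_1\neq\xi_2$. The corresponding functions $h_*e^v$ are two different positive solutions of \eqref{MA} with
$$
f=\exp\big(y+\Phi(\xi_1,y)z_*\big)\in C^\infty(S^{n-1}).
$$
They are $C^2$ close to $h_*$, so they satisfy $\nabla^2h+hI>0$, and they are $C^\infty$ by the Schauder estimates.
\end{proof}

\end{document}
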